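# Universality of the scaling limit of three-dimensional spanning trees under arbitrary finite-range interactions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider random spanning trees of $\mathbb Z^3$ weighted by a translation-invariant, finite-range interaction of any sign and any strength. We prove that in every ergodic Gibbs state the branches of the tree have, up to a linear map, the same scaling limit as those of the uniform spanning tree. In particular, a single branch converges to the scaling limit of three-dimensional loop-erased random walk. We also obtain convergence in bounded domains whenever the translation-invariant Gibbs state is unique, and convergence to $\mathrm{SLE}_2$ in the plane at every coupling. The proof rests on an exact representation of the interacting tree as a mixture of weighted spanning trees with uniformly elliptic conductances.

## 1 Introduction

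The theory of critical phenomena predicts that the scaling limit of a lattice model does not depend on the details of its local interactions. The uniform spanning tree (UST) is one of very few models whose scaling limit is known to exist in both two and three dimensions, so it is a natural place to test this prediction. By the work of Pemantle [Pem] and Wilson [Wil], its branches are loop-erased random walks (LERW), which Lawler introduced in 1980 [Law].

In the plane, Lawler, Schramm and Werner [LSW] identified the limit of a branch as $\mathrm{SLE}_2$. Yadin and Yehudayoff [YY] extended this to every planar graph on which random walk converges to Brownian motion.

In three dimensions, Kozma [Koz] constructed the scaling limit $\mathcal K$ of LERW. It is a simple curve [SS] of dimension $\beta\in(1,5/3]$ [Shi], and the convergence also holds in the natural parametrization [LS]. Hernández-Torres, Li and Shiraishi [HLS] identified this parametrization with the Minkowski content and found sharp one-point asymptotics. The limit of the whole tree was constructed in [ACHS]. Recently Cai, Li and Shiraishi [CLS], building on [Cai], characterized $\mathcal K$ through the Brownian loop soup.

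All these results concern trees generated by a Markov chain. If each leaf or each turn of the tree is given a weight, the matrix-tree theorem and Wilson's algorithm no longer apply. For the related dimer model, such perturbations have been treated at small coupling by renormalization, at the level of the height function [GMT]. We know of no result on the scaling limit of an interacting spanning tree in three dimensions, or at strong coupling in any dimension.

In this work we show that no finite-range interaction, however strong, changes the scaling limit by more than a linear map.

### 1.1 Main results

Let $E$ be the edge set of $\mathbb Z^d$, $d\ge2$. An **interaction** is an arbitrary function $\Phi:2^{E_0}\to\mathbb R$, where $E_0\subset E$ has $n<\infty$ elements. For $T\subset E$, let $T_x=(T-x)\cap E_0$ be the pattern seen at $x$.

For finite $V\subset\mathbb Z^d$, let $E(V)$ be the set of edges with an endpoint in $V$, and identify all vertices outside $V$. The **interacting spanning tree** in $V$ is the following law on spanning trees of this wired graph:
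$$
P^\Phi_V(T)\propto\exp\Big(\sum_{x:\,x+E_0\subset E(V)}\Phi(T_x)\Big).\tag{1.1}
$$
For example, if $E_0$ consists of the edges at the origin and $\Phi(t)=h1_{\{|t|=1\}}$, each leaf has weight $e^h$.

We now pass to infinite volume. For a cube $\Lambda$, let $E_\Lambda$ be the set of edges inside $\Lambda$, let $\partial\Lambda$ be its inner vertex boundary, and put
$$\Lambda^+=\{x:(x+E_0)\cap E_\Lambda\ne\emptyset\}.$$
A boundary condition $b=(\pi,\xi)$ consists of a partition $\pi$ of $\partial\Lambda$ and a set $\xi\subset E\setminus E_\Lambda$. Let $P_\Lambda^b$ be the law of $t\cup\xi$, where $t$ is a spanning tree of the quotient graph $\Lambda/\pi$, chosen with weight $\exp\sum_{x\in\Lambda^+}\Phi((t\cup\xi)_x)$.

A **Gibbs state** is a law on $2^E$ which, for every cube $\Lambda$, is a mixture of the laws $P^b_\Lambda$ (compare [HH]). Every local limit of finite-volume measures with wired, free or periodic boundary is a Gibbs state. States that are translation-invariant and ergodic always exist; see Subsection 3.1. We call $\Phi$, or a state, **symmetric** if it is invariant under signed permutations of the coordinates.

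We will see that in a Gibbs state every vertex has a unique path to infinity, which we call its branch. In a wired tree, the branch is the path to the boundary. Given an invertible matrix $L$ and $m>0$, draw the tree on the lattice
$$\mathbb G_m=m^{-1}L\mathbb Z^d .$$
Fix distinct points $x_1,\dots,x_k$. Let $\gamma_m^j$ be the branch from the vertex nearest to $x_j$, stopped when it meets $\gamma^1_m\cup\dots\cup\gamma_m^{j-1}$. The tuple
$$\Gamma_m=(\gamma_m^1,\dots,\gamma_m^k)$$
describes the subtree spanned by these points. Curves are considered modulo increasing reparametrization, with the uniform distance on the sphere $\mathbb R^d\cup\{\infty\}$.

Our first result is the following.

**Theorem 1.1.** *Let $d=3$, let $\Phi$ be any interaction, and let $P$ be any ergodic Gibbs state. There is an invertible matrix $L$ such that, for all $k$ and $x_1,\dots,x_k$, the tuple $\Gamma_m$ converges in law as $m\to\infty$. The limit is the same as for the UST with $L=I$. In particular, the branch from the origin converges to the scaling limit of infinite LERW. If $\Phi$ and $P$ are symmetric, one can take $L=I$.*

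The matrix $L$ cannot be omitted, since $\Phi$ may favour one coordinate direction.

Theorem 1.1 comes from a structural result that holds in every dimension. For conductances $\mathbf a:E\to[1/\lambda,\lambda]$, let $\mathrm{USF}_{\mathbf a}$ be the infinite-volume limit of the spanning tree with weight $\prod_{e\in T}\mathbf a(e)$.

**Theorem 1.2.** *For every $d\ge2$ and every $\Phi$ there is $\lambda<\infty$ such that every Gibbs state has the form*
$$P=\int \mathrm{USF}_{\mathbf a}\ \mathbb P(d\mathbf a)$$
*for a law $\mathbb P$ on $[1/\lambda,\lambda]^E$. If $P$ is ergodic, so is $\mathbb P$. If $\Phi$ and $P$ are symmetric, so is $\mathbb P$.*

We next turn to bounded domains.

**Theorem 1.3.** *Let $d=3$ and suppose that $\Phi$ has a unique translation-invariant Gibbs state. This holds in particular if*
$$\max\Phi-\min\Phi<\frac1{2n^2}.\tag{1.2}$$
*Let $L$ be the matrix of that state, and let $D$ be a bounded Lipschitz domain containing $x_1,\dots,x_k$. Under the law (1.1) in $D\cap\mathbb G_m$, the tuple $\Gamma_m$ converges in law to the same limit as for the wired UST in $D$. If $\Phi$ is symmetric, one can take $L=I$.*

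The continuum results of [HLS] therefore describe the interacting model as well.

**Corollary 1.4.** *In Theorem 1.3, let $\Phi$ be symmetric and let $D$ be the unit ball. Then the branch $\gamma_m$ from the origin converges to $\mathcal K$. For $x\in D\setminus\{0\}$, $d_x=\min\{|x|,1-|x|\}$ and $r<d_x/2$,*
$$\lim_{m\to\infty}P\big(\gamma_m\cap B(x,r)\neq\emptyset\big)=c_1\,g(x)\,r^{3-\beta}\big[1+O(d_x^{-c}r^\delta)\big].$$
*Here $c_1,c,\delta$ and $g$ are the constants and the one-point function of LERW from [HLS, Theorem 1.4]. None of them depends on $\Phi$.*

Finally, the method applies in the plane.

**Theorem 1.5.** *Let $d=2$, let $\Phi$ be any interaction, and let $P$ be any ergodic Gibbs state. There is an invertible $L$ such that the branch from the origin, stopped on leaving the unit disc, converges in law to the same limit as for the UST, namely stopped whole-plane $\mathrm{SLE}_2$. If $\Phi$ and $P$ are symmetric, one can take $L=I$.*

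**Remark 1.6.** 1) For uniformly elliptic conductances, $\mathrm{USF}_{\mathbf a}$ is connected if and only if $d\le4$ ([BLPS, LPS]; see [Mak, Section 3.2.1]). By Theorem 1.2, Pemantle's dichotomy holds in every Gibbs state of every interaction.

2) Our results concern unparametrized curves. We do not prove that the number of edges of an interacting branch, suitably rescaled, converges to the Minkowski content. Hard constraints ($\Phi=-\infty$) are not covered.

### 1.2 Proof overview

The starting point is elementary: every strictly positive function on $2^{E_0}$ is a positive combination of functions $t\mapsto\prod_{e\in t}\kappa(e)$ with $0<\kappa<\infty$. We expand each factor $e^{\Phi(T_x)}$ in this way and record the chosen term as a random mark at $x$. Given the marks, the tree is a weighted spanning tree.

The construction is in the spirit of Edwards and Sokal [ES]. Its closest precedent is the treatment of gradient fields as Gaussian mixtures in [BK, BS], which covers a special class of potentials. For trees, no restriction on the interaction is needed.

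The resulting conductances have long-range dependence and may undergo phase transitions. All we know is that they are elliptic and ergodic. This suffices for homogenization, but gives no rate of convergence, whereas Kozma's comparison method requires one. We therefore identify the limit through the characterization in [CLS]. That paper also announces work with Croydon on universality for the UST, which we do not use.

To apply the characterization, we must show that a walk which comes close to a LERW hits it. On $\mathbb Z^3$ this is the Beurling-type estimate of [Koz, SS], proved there using cut points. We give a different proof that needs only ellipticity. An inequality of Lyons, Peres and Schramm forces the walk to erase a sizeable loop on every long stretch. On the other hand, a piece of LERW with small capacity is unlikely to carry such a loop.

### 1.3 Organization of this work

Section 2 collects notation and known results. In Section 3 we prove Theorem 1.2, uniqueness under (1.2), and homogenization. Section 4 contains the hittability estimate, and Section 5 the convergence of weighted trees. We prove Theorems 1.1 and 1.3 in Section 6, and Theorem 1.5 in Section 7.

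The letters $c,C$ denote positive constants whose values may vary. They may depend on $d$, $\Phi$, $\lambda$ and $L$, but never on the particular conductances.

## 2 Notation and some useful facts

### 2.1 General notation

We write $B(x,r)$ for a ball or for its set of lattice points, and $F^\varepsilon$ for the closed $\varepsilon$-neighbourhood of $F$. Let $\Omega=[1/\lambda,\lambda]^E$. For $\mathbf a\in\Omega$, put $\mathbf a^x(e)=\mathbf a(x+e)$.

The walk $X$ jumps across each edge $e$ at rate $\mathbf a(e)$. When only its path matters, we use its jump chain. We write $\tau_V$ for the exit time from $V$, and $H_F(y,u)$ for the probability that the walk from $y$ first hits $F$ at $u$.

For a finite path $X[0,\tau]$, set $s_{-1}=-1$ and $\omega_l=X(s_{l-1}+1)$, where $s_l$ is the time of the last visit to $\omega_l$. Then $\omega=\mathrm{LE}(X[0,\tau])$ is the loop-erasure, and $\ell_l=X[s_{l-1}+1,s_l]$ is the **erased loop** rooted at $\omega_l$. The time intervals of the erased loops partition $[0,\tau]$.

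### 2.2 Random walk estimates

Uniformly in $\mathbf a\in\Omega$, the walk satisfies Gaussian heat kernel bounds and the Harnack inequality, and its heat kernel is Hölder continuous [Del, SZ]. Its exit time from a ball of radius $r$ is of order $r^2$.

For $d=3$, the Green function satisfies $G(x,y)\asymp(1+|x-y|)^{-1}$. For finite $F$ we have
$$P_y(X\text{ hits }F)=\sum_uG(y,u)e_F(u),$$
where the equilibrium measure $e_F$ has total mass $\operatorname{cap}F$. Capacity is monotone and subadditive, and $\operatorname{cap}B(x,r)\le Cr$ for $r\ge1$. For any nonzero measure $\pi$ on $F$,
$$
\operatorname{cap}F\ge\frac{\pi(F)}{\max G\pi},\qquad \operatorname{cap}F\ge\frac{\pi(F)^2}{\langle\pi,G\pi\rangle}.\tag{2.1}
$$
The last-exit decomposition gives, for $F\subset B(x,r)$ and $y\in B(x,2r)$,
$$
P_y\big(X\text{ hits }F\text{ before leaving }B(x,4r)\big)\ge c\operatorname{cap}(F)/r.\tag{2.2}
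$$

We will also use the following inequality.

**Lemma 2.1** ([LPS, Lemma 4.1 and Remark 1.3]). *Let $X,Y$ be independent copies of a transient or killed Markov chain, with arbitrary starting points. Let $X'$ be $X$ preceded by any fixed finite sequence of states. Then*
$$P\big(Y\text{ meets }\mathrm{LE}(X')\big)\ge2^{-8}P(Y\text{ meets }X).$$

### 2.3 Weighted spanning trees

Let $f$ be an edge of a finite network, neither a loop nor a bridge. By the Feder–Mihail theorem (see [LP]), the tree conditioned on $f\notin T$ stochastically dominates $T\setminus\{f\}$ conditioned on $f\in T$. In a monotone coupling the two sets differ by exactly one edge. This has two consequences.

* **(T1)** The trees before and after changing one conductance can be coupled to differ in at most two edges.
* **(T2)** The trees before and after identifying two vertices can be coupled so that the second is the first with one edge removed.

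For $\mathbf a\in\Omega$, the free and wired infinite-volume limits coincide. Indeed, this is equivalent to the absence of nonconstant harmonic functions of finite energy [BLPS]. That property holds on $\mathbb Z^d$ and is preserved by bounded changes of the conductances [LP]. Every component of $\mathrm{USF}_{\mathbf a}$ is a one-ended tree; see [BLPS] for $d=2$ and [LMS] for $d\ge3$.

By Wilson's algorithm, given $\gamma^1_m,\dots,\gamma_m^{j-1}$, the path $\gamma_m^j$ is the loop-erasure of a walk stopped on these paths or on the wired boundary. For $d\geq3$ this also holds in infinite volume, with the root at infinity [BLPS].

### 2.4 Loop measures

Let $\nu$ be the unrooted random walk loop measure. Write $\nu_V(F,F')$ for the mass of loops in $V$ that meet both $F$ and $F'$.

Let $V$ be finite and $\omega=\mathrm{LE}(X[0,\tau_V])$. Given $\omega$, the erased loops are independent, and for $U\ni\omega_l$,
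$$
P(\ell_l\subset U\mid\omega)=\exp\big(-\nu\{\text{loops in }V\setminus\omega[0,l-1]\text{ through }\omega_l,\text{ not contained in }U\}\big);\tag{2.3}
$$
see [LL, Chapter 9]. The families of loops for different $l$ are disjoint. Hence, for $A\subset V$,
$$
E\big[1_{\{\omega\cap A=\emptyset\}}e^{-\nu_V(\omega,A)}\big]=P\big(X[0,\tau_V]\cap A=\emptyset\big).\tag{2.4}
$$

**Lemma 2.2.** *Let $A\subset V$ be finite and disjoint from $F$. For $u,v\in A$, let $Q(u,v)$ be the probability that the walk from $u$ hits $F$ and next enters $A$ at $v$, all without leaving $V$. If $q=\sum_v\max_uQ(u,v)\le1/2$, then $\nu_V(A,F)\le2q$.*

*Proof.* A loop meeting both sets consists of $j\ge1$ passages of the type counted by $Q$. Rooting it at the start of a uniformly chosen passage gives $\nu_V(A,F)=\sum_jj^{-1}\operatorname{Tr}Q^j$. Finally, $\operatorname{Tr}Q^j\le q^j$. ∎

### 2.5 The scaling limit of 3D LERW

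For a domain $D\subset\mathbb R^3$, let $\nu_D$ be the Brownian loop measure in $D$, and let $W$ be a standard Brownian motion.

**Theorem 2.3** ([CLS, Theorems 1.1 and 1.2, Section 2.4]). *Let $D$ be a bounded connected Lipschitz domain and $x\in D$. There is exactly one law on compact connected sets $K\subset\overline D$, containing $x$ and meeting $\partial D$ in a single point, such that*
$$
E\big[1_{\{K\cap A=\emptyset\}}e^{-\nu_D(K,A)}\big]=P_x\big(W[0,\tau_D]\cap A=\emptyset\big)\quad\text{for all compact }A\subset D.\tag{2.5}
$$
*It is the scaling limit of LERW on $\mathbb Z^3$, and it is carried by simple arcs from $x$ to $\partial D$.*

We write $\mathfrak m_{D,x}$ for this law, viewed as a law on curves.

## 3 The conductance representation

### 3.1 Proof of Theorem 1.2

Write $w=e^\Phi$ and fix $0<w_0<\min w$.

**Lemma 3.1.** *There are a finite set $S$ containing an element $*$, numbers $\rho_s>0$, and functions $\kappa_s:E_0\to(0,\infty)$, with $\rho_*=w_0$ and $\kappa_*\equiv1$, such that*
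$$
w(t)=\sum_{s\in S}u(s,t),\qquad u(s,t):=\rho_s\prod_{e\in t}\kappa_s(e),\qquad t\subset E_0.\tag{3.1}
$$

*Proof.* For $s,t\subset E_0$ and $0<\delta<1/2$, let
$$N(s,t)=\delta^{|s\triangle t|}(1-\delta)^{n-|s\triangle t|}.$$
This symmetric matrix tends to the identity as $\delta\to0$. For small $\delta$ it is therefore invertible, and the vector $p=N^{-1}(w-w_0)$ is strictly positive. Moreover,
$$N(s,t)=N(s,\emptyset)\prod_{e\in t}\kappa_s(e),\qquad \kappa_s(e)=\begin{cases}(1-\delta)/\delta,&e\in s,\\ \delta/(1-\delta),&e\notin s.\end{cases}$$
Take $S=\{*\}\cup2^{E_0}$ and $\rho_s=p(s)N(s,\emptyset)$. ∎

Given $T$, sample independent **marks** $\sigma_x\in S$ with
$$
P(\sigma_x=s\mid T)=u(s,T_x)/w(T_x),\tag{3.2}
$$
and define
$$
\mathbf a_\sigma(e)=\prod_{x:\,e-x\in E_0}\kappa_{\sigma_x}(e-x).\tag{3.3}
$$
Then $\mathbf a_\sigma\in\Omega$ with $\lambda=((1-\delta)/\delta)^n$.

*Proof of Theorem 1.2.* Under $P^b_\Lambda$, the joint weight of $t$ and $(\sigma_x)_{x\in\Lambda^+}$ is
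$$
\prod_{x\in\Lambda^+}u\big(\sigma_x,(t\cup\xi)_x\big)=Z(\sigma,\xi)\prod_{e\in t}\mathbf a_\sigma(e),\tag{3.4}
$$
where $Z$ does not depend on $t$. Given these marks, $t$ is thus the $\mathbf a_\sigma$-weighted spanning tree of $\Lambda/\pi$.

Now let $P$ be a Gibbs state, and let $\mathcal A$ be an increasing event depending on finitely many edges. By (3.4) and (T2), for large $\Lambda$ the conditional probability $P(\mathcal A\mid\sigma_x,\,x\in\Lambda^+)$ lies between the probabilities of $\mathcal A$ for the wired and the free $\mathbf a_\sigma$-weighted trees of $\Lambda$. As $\Lambda\uparrow\mathbb Z^d$, both bounds tend to $\mathrm{USF}_{\mathbf a_\sigma}(\mathcal A)$. Martingale convergence gives
$$P(\mathcal A\mid\sigma)=\mathrm{USF}_{\mathbf a_\sigma}(\mathcal A).$$
Such events determine the law, so we may take $\mathbb P$ to be the law of $\mathbf a_\sigma$.

The pair $(T,\sigma)$ is a translation-equivariant function of $T$ and an independent i.i.d. field. It is therefore ergodic if $T$ is. The construction in Lemma 3.1 commutes with the symmetries of $\Phi$, which proves the last claim. ∎

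We add a word on existence. The set of boundary conditions is compact and $b\mapsto P_\Lambda^b$ is continuous, so the Gibbs states form a compact convex set. Limits of spatial averages of (1.1) give translation-invariant ones.

Under a translation-invariant law, an invariant event agrees a.s. with a tail event [Geo, Proposition 14.9]. Conditioning on it only reweights the boundary conditions, and so preserves the Gibbs property. Hence the extreme translation-invariant Gibbs states are ergodic. In particular, a unique such state is ergodic.

### 3.2 Uniqueness at weak coupling

**Proposition 3.2.** *Under (1.2) there is exactly one translation-invariant Gibbs state.*

*Proof.* By (1.2), we can choose $w_0$ so that $q=1-w_0/\max w$ satisfies $2n^2q<1$. Whatever $T$ is, each mark equals $*$ with probability at least $1-q$.

Fix $\Lambda$ and two boundary conditions $b,b'$. Let $\mathcal W$ be the minimum of $E|t\triangle t'|$ over couplings of the two trees in $E_\Lambda$. Starting from an optimal coupling, sample the marks given the trees, and then resample the trees given the marks. By (3.4), this preserves both laws.

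The patterns of the two configurations differ at no more than $n|t\triangle t'|+C|\partial\Lambda|$ sites of $\Lambda^+$. At each such site the marks can be coupled to agree with probability at least $1-q$. At all other sites they can be taken equal.

A differing mark affects at most $n$ conductances, and so costs at most $2n$ edges by (T1). Passing from $\pi$ to $\pi'$ through the fully wired partition costs at most $2|\partial\Lambda|$ edges by (T2). Thus
$$\mathcal W\le2n^2q\,\mathcal W+C|\partial\Lambda|,$$
and $\mathcal W\le C'|\partial\Lambda|$.

Any two Gibbs states can therefore be coupled with $o(|\Lambda|)$ expected disagreements in $E_\Lambda$. If both are translation-invariant, averaging over the translates of a local event shows that they give it the same probability. ∎

### 3.3 Homogenization

Let $\mathbb P$ be an ergodic law on $\Omega$. We say that a sequence $\mathbf a_m\in\Omega$, with $m\to\infty$, is **$\mathbb P$-equidistributed** if
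$$
m^{-d}\sum_{x\in\mathbb Z^d}\varphi(x/m)\,\psi(\mathbf a_m^x)\to\mathbb E[\psi]\int\varphi\qquad\text{for all }\varphi\in C_c(\mathbb R^d),\ \psi\in C(\Omega).\tag{3.5}
$$
By the ergodic theorem, the constant sequence $\mathbf a_m=\mathbf a$ has this property $\mathbb P$-a.s.

Draw the walk in $\mathbf a_m$ on $\mathbb G_m$ and speed it up by $m^2$. We call $(\mathbf a_m,L)$ a **Brownian sequence** if the heat kernel of this walk, multiplied by $m^d/|\det L|$, converges to the Brownian heat kernel locally uniformly in $t>0$ and in space. By the Gaussian bounds, the walk then converges in law to $W$ whenever its starting point converges.

The next proposition is classical for a fixed environment [JKO]. We include the proof because Theorem 1.3 requires varying environments.

**Proposition 3.3.** *There is an invertible $L=L(\mathbb P)$ such that $(\mathbf a_m,L)$ is a Brownian sequence whenever $(\mathbf a_m)$ is $\mathbb P$-equidistributed. If $\mathbb P$ is symmetric, $L$ is a multiple of $I$.*

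*Proof.* For $\psi\in C(\Omega)$, let $D_i\psi(\mathbf a)=\psi(\mathbf a^{e_i})-\psi(\mathbf a)$, with adjoint $D_i^*$ in $L^2(\mathbb P)$. Consider three classes of fields in $L^2(\mathbb P;\mathbb R^d)$:

* the gradients $D\psi$;
* the constants;
* the fields $J_i=\sum_jD_j^*S_{ij}$, with $S_{ij}=-S_{ji}\in C(\Omega)$.

These classes are mutually orthogonal, and together they span a dense subspace. Indeed, a field $F$ orthogonal to the first and third satisfies $\sum_iD_i^*F_i=0$ and $D_iF_j=D_jF_i$. Hence $\sum_iD_i^*D_iF_j=0$, and $F$ is constant by ergodicity. Note also that each $J$ has mean zero and is exactly divergence-free.

Let $\mathsf a$ be the diagonal matrix with entries $\mathbf a(\{0,e_i\})$. Choose $\Psi^k$ in the closure of the gradients so that $\mathsf a(e_k+\Psi^k)$ is orthogonal to all gradients. Define
$$\bar{\mathsf a}e_k=\mathbb E[\mathsf a(e_k+\Psi^k)].$$
The matrix $\bar{\mathsf a}$ is symmetric and positive definite, and it is scalar if $\mathbb P$ is symmetric. By the decomposition above, for every $\varepsilon>0$ there are continuous $\psi^k$ and fields $J^k$ of the third class with
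$$
\|\mathsf a(e_k+D\psi^k)-\bar{\mathsf a}e_k-J^k\|_{L^2(\mathbb P)}\le\varepsilon.\tag{3.6}
$$

We work on $m^{-1}\mathbb Z^d$, with the rescaled gradient $\nabla_m$ and the normalized inner product. Local functions at $x$ are evaluated at $\mathbf a_m^{mx}$. For $f\in C_c(\mathbb R^d)$, let $u_m$ solve the resolvent equation
$$
\langle u_m,v\rangle+\langle\nabla_mu_m,\mathsf a\nabla_mv\rangle=\langle f,v\rangle\quad\text{for all finitely supported }v.\tag{3.7}
$$
The energies of the $u_m$ are bounded. By the heat kernel estimates, along a subsequence $u_m\to u\in H^1$ uniformly and $\nabla_mu_m\to\nabla u$ weakly.

For $\varphi\in C_c^\infty$, use $v=\varphi+m^{-1}\sum_k\psi^k\partial_k\varphi$ in (3.7). By (3.5) and (3.6),
$$\mathsf a\nabla_mv=\bar{\mathsf a}\nabla\varphi+\sum_kJ^k\partial_k\varphi+r_m,\qquad\limsup_m\|r_m\|_2\le C(\varphi)\varepsilon.$$
Since $J^k$ is divergence-free, summation by parts gives
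$$\langle\nabla_mu_m,J^k\partial_k\varphi\rangle=-\langle u,J^k\cdot\nabla\partial_k\varphi\rangle+o(1).$$
This tends to $0$ by (3.5), because $\mathbb EJ^k=0$. Letting $\varepsilon\to0$, we find $u-\operatorname{div}(\bar{\mathsf a}\nabla u)=f$.

The resolvents thus converge uniformly, and so do the semigroups by the Trotter–Kato theorem. Equicontinuity of the heat kernels upgrades this to their locally uniform convergence. Take $L=(2\bar{\mathsf a})^{-1/2}$. ∎

## 4 A hittability estimate

In this section $d=3$ and the environments are arbitrary elements of $\Omega$. For $F\subset\mathbb G_m$, put
$$h_m(F;\varepsilon,\delta)=\sup_{y\in\mathbb G_m\cap F^\varepsilon}P_y\big(X\text{ leaves }B(y,\delta)\text{ before hitting }F\big).$$
We call a sequence $(F_m)$ **hittable** if
$$\lim_{\varepsilon\to0}\limsup_{m}h_m(F_m;\varepsilon,\delta)=0\qquad\text{for every }\delta>0.$$
Finite unions of hittable sequences are hittable. If $D$ is a bounded Lipschitz domain, $\mathbb G_m\setminus D$ is hittable, by the exterior cone condition and (2.2).

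**Proposition 4.1.** *Fix $R,\delta_0>0$. Let $V_m\subset\mathbb G_m\cap B(0,R)$, and let $\omega^m$ be the LERW in $V_m$ from a point at distance at least $\delta_0$ from $\mathbb G_m\setminus V_m$. Then for all $\delta,\zeta>0$,*
$$\lim_{\varepsilon\to0}\limsup_{m\to\infty}P\big(h_m(\omega^m;\varepsilon,\delta)>\zeta\big)=0.$$

We first prove three lemmas on $\mathbb Z^3$, using the jump chain.

**Lemma 4.2.** *If $\rho\geq C$ and $\operatorname{cap}F\le c\rho$, the loops of diameter at least $\rho$ that meet $F$ have $\nu$-mass at most $C\operatorname{cap}(F)/\rho$.*

*Proof.* Partition space into cubes of side $\rho/20$. Colour them with a bounded number of colours so that cubes of the same colour are at distance at least $\rho$.

Let $F_i$ be the parts of $F$ in the cubes of one colour, and let $\Sigma=\sum_i\operatorname{cap}F_i$. The potential of $\sum_ie_{F_i}$ is at most $1+C\Sigma/\rho$. By (2.1), $\operatorname{cap}F\ge\Sigma/(1+C\Sigma/\rho)$. For small $c$ this implies $\Sigma\le2\operatorname{cap}F$.

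A loop of diameter at least $\rho$ that meets $F_i$ leaves the ball $B_i$ of radius $\rho/3$ concentric with its cube. Apply Lemma 2.2 to $F_i$ and $B_i^c$. By Harnack's inequality, $Q(u,v)\le CH_{F_i}(y_0,v)$ for a fixed vertex $y_0$ on the boundary of $B_i$. Hence $q\le C\operatorname{cap}(F_i)/\rho$. Summing over $i$ and over the colours proves the lemma. ∎

Fix a scale $s$ and let $t$ be a stopping time. Let $t'$ and $t''$ be the first times after $t$ at which $X$ leaves $B(X_t,s)$ and $B(X_t,6s)$ respectively. We call $[t,t'']$ a **stage**. The stage is **active** if $X[t',t'']$ contains a vertex of $\mathrm{LE}(X[0,t'])$ at distance at least $\theta s$ from $X_{t'}$.

**Lemma 4.3.** *There are $\theta,p_0,s_*>0$ such that for $s\ge s_*$, conditionally on $X[0,t]$, the stage is active with probability at least $p_0$. If it is active and $t''\le\tau_V$, then the erased loop of $X[0,\tau_V]$ containing the time $t'$ has diameter at least $\theta s$.*

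*Proof.* Condition on $X[0,t]$ and put $x=X_t$. Let $\pi$ be the occupation measure of the walk from time $t$ until it leaves $B(x,s/4)$. Its mass is at least $cs^2$ with probability at least $1/2$, and
$$E\langle\pi,G\pi\rangle\le C\sum_{u,v\in B(x,s)}G(x,u)G(u,v)^2\le Cs^3.$$
By (2.1), the support of $\pi$ has capacity at least $cs$ with probability at least $1/4$.

Let $Y$ be an independent walk from a uniform vertex of $B(x,s/2)$, stopped on leaving $B(x,s)$. By (2.2), $Y$ meets $X[t,t']$ with probability at least $c$. By Lemma 2.1, it then meets
$$F=\mathrm{LE}(X[0,t'])\cap B(x,s+1)$$
with probability at least $2^{-8}c$.

Given $F$, the probability that $Y$ hits $F$ is at most $C\operatorname{cap}(F)/s$, because $G(y,u)$ averages to at most $C/s$ over the starting point $y$. Thus $E\operatorname{cap}F\ge cs$. Since $\operatorname{cap}F\le Cs$, we have $\operatorname{cap}F\ge c's$ with probability at least $c'$.

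On this event, $F\setminus B(X_{t'},\theta s)$ has capacity at least $c's/2$, provided $\theta$ is small. By (2.2), the walk hits this set during $[t',t'']$ with probability at least $c$. This proves the first claim.

For the second, let $\omega'=\mathrm{LE}(X[0,t'])$, and let $j$ be the least index such that $X[t',\tau_V]$ visits $\omega'_j$. The final loop-erasure begins with $\omega'[0,j]$. Its erased loop $\ell_j$ contains the time $t'$ and every vertex $\omega'_i$ with $i\ge j$. These vertices include $X_{t'}$ and the vertex that makes the stage active. ∎

**Lemma 4.4.** *There is $\eta>0$ with the following property. Let $V\subset B(0,R)$, $R\ge s\ge C$, $q\in\mathbb N$ and $\omega=\mathrm{LE}(X[0,\tau_V])$. Let $\mathcal B$ be the event that $\omega$ has a subpath of diameter at least $50qs$ and capacity at most $\eta s$. Then*
$$P(\mathcal B)\le C(R/s)^2(1-p_0)^q.$$

*Proof.* Cut the walk into consecutive stages, starting at time $0$. Each has conditional expected duration at least $cs^2$. The stages begun before $\tau_V$ all end before the walk leaves $B(0,8R)$, so their expected number is at most $C(R/s)^2$.

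Let $\mathcal I$ be the event that there are $q$ consecutive inactive stages, the first of which begins before $\tau_V$. By Lemma 4.3,
$$P(\mathcal I)\le C(R/s)^2(1-p_0)^q.$$

On $\mathcal B$, choose such a subpath $\omega[i,i']$ as a function of $\omega$. Apply (2.3) and Lemma 4.2 with $\rho=\theta s/3$. If $\eta$ is small, then with conditional probability at least $1/2$, each of $\ell_i,\dots,\ell_{i'}$ stays within distance $\theta s/3$ of its root.

Suppose this happens. The walk on the time interval $[s_{i-1}+1,s_{i'}]$ has diameter at least $50qs$, while each stage has diameter at most $13s$. The interval therefore contains $q$ consecutive stages. By the second claim of Lemma 4.3, none of them is active. Hence $P(\mathcal B)\le2P(\mathcal I)$. ∎

*Proof of Proposition 4.1.* A linear change of coordinates only changes the constants, so we may take $L=I$.

Apply Lemma 4.4 with $q=\lceil Cj\rceil$ and $s=2^{-j}m/(50q)$. If $C$ is large, the bound is at most $C(R)2^{-j}$. Fix $J<J'$ with $2^{-J}\le\min(\delta,\delta_0)/20$. For large $m$, the following holds outside an event of probability $C(R)2^{-J}$: for each $j\in[J,J']$, every subpath of $\omega^m$ of diameter at least $2^{-j}$ has lattice capacity at least $c2^{-j}m/j$.

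Let $y$ be within $2^{-J'}$ of $\omega^m$. Since $\operatorname{diam}\omega^m\ge\delta_0$, each ball $B(y,3\cdot2^{-j})$ contains such a subpath. By (2.2), a walk from $B(y,6\cdot2^{-j})$ hits it before leaving $B(y,12\cdot2^{-j})$ with probability at least $c/j$. Using every second scale,
$$h_m(\omega^m;2^{-J'},\delta)\le\prod_{J\le j\le J',\ j\text{ even}}(1-c/j).$$
The product tends to $0$ as $J'\to\infty$. Now let $J\to\infty$. ∎

We will use Proposition 4.1 in the following form. Pass to a subsequence along which the numbers $h_m(\omega^m;\varepsilon,\delta)$, for rational $\varepsilon,\delta$, converge in law jointly with any other tight variables. Their limits are monotone in $\varepsilon$, and so tend to $0$ a.s. as $\varepsilon\to0$. By Skorokhod's theorem, **we may assume that all these variables converge a.s. and that $(\omega^m)$ is a.s. hittable.**

## 5 Convergence of weighted spanning trees

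Throughout this section $d=3$ and $(\mathbf a_m,L)$ is a Brownian sequence. We write $D_m=D\cap\mathbb G_m$. Our aim is the following.

**Proposition 5.1.** *Let $D$ be a bounded Lipschitz domain or $\mathbb R^3$, and let $x_1,\dots,x_k\in D$ be distinct. For the $\mathbf a_m$-weighted wired tree in $D_m$, or for $\mathrm{USF}_{\mathbf a_m}$ when $D=\mathbb R^3$, the tuple $\Gamma_m$ converges in law. The limit depends only on $D$ and $x_1,\dots,x_k$.*

### 5.1 Loop masses

**Lemma 5.2.** *Let $D$ be a bounded Lipschitz domain and let $A\subset D$ be compact. The following holds for all $\rho>0$ outside a countable set depending only on $A$ and $D$. If $(K_m)$ is hittable, $K_m\to K$ in the Hausdorff metric, and $A^\rho\subset D\setminus K$, then*
$$\nu_{D_m}(K_m,A^\rho)\to\nu_D(K,A^\rho).$$

*Proof.* We first note that $\nu$, restricted to loops in $D_m$, converges weakly to $\nu_D$ on loops of diameter bounded away from zero. On nonconstant loops, $\nu$ is the image of
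$$\sum_x\int_0^\infty\frac{dt}{t}\,P_x\big(X[0,t]\in\cdot\,,\ X_t=x\big);$$
see [LeJ]. For $t$ in a compact subset of $(0,\infty)$, the local limit theorem and the Gaussian bounds give convergence of these bridge measures. The same bounds make the contributions of small and large $t$ uniformly small. Loops in $\overline D$ that touch $\partial D$ have Brownian measure zero, by the exterior cone condition.

Discard those $\rho$ for which $\nu_D$ charges the loops at distance exactly $\rho$ from $A$. Put $3\delta=\operatorname{dist}(K,A^\rho)$. For $\varepsilon<\delta$, the portmanteau theorem gives
$$\limsup_m\nu_{D_m}(K_m,A^\rho)\le\nu_D(K^\varepsilon,A^\rho),\qquad\liminf_m\nu_{D_m}(K^\varepsilon,A^\rho)\ge\nu_D(K,A^\rho).$$
As $\varepsilon\to0$, the first upper bound decreases to $\nu_D(K,A^\rho)$. It remains to show that the loops which meet $A^\rho$ and $K^\varepsilon$ but avoid $K_m$ have small mass.

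Apply Lemma 2.2 to $A^\rho$ and $K^\varepsilon$ in $V=D_m\setminus K_m$. After reaching $K^\varepsilon$, the walk must travel a distance $\delta$ without hitting $K_m$. For large $m$, therefore,
$$Q(u,v)\le h_m(K_m;2\varepsilon,\delta)\max_zH_{A^\rho}(z,v),$$
where $z$ ranges over the points of $D_m$ at distance at least $\delta/2$ from $A^\rho$. Cover these points by finitely many balls of radius $\delta/8$. Harnack's inequality gives
$$\sum_v\max_zH_{A^\rho}(z,v)\le C(D,\delta).$$
Thus $q\le C(D,\delta)h_m(K_m;2\varepsilon,\delta)$, which tends to $0$ as $m\to\infty$ and then $\varepsilon\to0$. ∎

### 5.2 A single branch

**Lemma 5.3.** *Let $D$ be a bounded connected Lipschitz domain. The LERW $\omega^m$ in $D_m$ from $x_m\to x\in D$ converges in law, as a curve, to $\mathfrak m_{D,x}$.*

*Proof.* Let $X^m$ be the walk in continuous time. Let $\gamma^m(t)$ be the root of the erased loop in progress at time $t$; this parametrizes $\omega^m$. If $\gamma^m$ is not constant on $[s,t]$, every value it takes there is visited by $X^m$ during $[s,t]$. Hence the modulus of continuity of $\gamma^m$ is bounded by that of $X^m$, and the pairs $(X^m,\gamma^m)$ are tight.

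Let $(W,\gamma)$ be a subsequential limit, with $(\omega^m)$ a.s. hittable. Then $\gamma$ runs from $x$ to $W(\tau_D)$, and
$$
\gamma[s,t]\subset W[s,t]\quad\text{whenever }\gamma\text{ is not constant on }[s,t].\tag{5.1}
$$
Its trace $K$ is compact and connected, contains $x$, and meets $\partial D$ only at $W(\tau_D)$.

Fix a compact $A\subset D$. For all but countably many small $\rho$, Lemma 5.2 applies, and a.s. neither $K$ nor $W[0,\tau_D]$ is at distance exactly $\rho$ from $A$. For such $\rho$, bounded convergence in (2.4) gives (2.5) with $A^\rho$ in place of $A$. Letting $\rho\downarrow0$ gives (2.5) for $A$. By Theorem 2.3, $K$ is a simple arc with law $\mathfrak m_{D,x}$.

It remains to check that $\gamma$ traverses $K$ monotonically. If it did not, some point of $K$ would be crossed forwards, backwards and forwards again, during three disjoint time intervals. By (5.1), that point would be a triple point of $W$. Three-dimensional Brownian motion has no triple points [DEKT]. ∎

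**Lemma 5.4.** *Let $(F_m)$ be hittable, with each $F_m$ containing all of $\mathbb G_m$ outside a fixed ball. Suppose $F_m\to F$ in the Hausdorff distance, with $F$ closed, and $x_m\to x\notin F$. Then the LERW from $x_m$ to $F_m$ converges in law, and the limit depends only on $(F,x)$.*

*Proof.* Exhaust the component of $x$ in $F^c$ by relatively compact smooth connected domains $U_i\ni x$. Let $\tau$ be the hitting time of $F_m$. For fixed $i$ and large $m$ we have $\tau_{U_i}\le\tau$.

Fix $\delta_1>0$. By hittability, we can choose first $\delta_2$ small and then $i$ large so that $\partial U_i\subset F^{\delta_2}$ and, for large $m$, the following both hold with probability at least $1-\delta_1$:

* from its first visit to $F^{3\delta_2}$ until $\tau$, the walk stays in a ball of radius $\delta_1$;
* $X[\tau_{U_i},\tau]\subset B:=B(X(\tau_{U_i}),\delta_2)$.

By the second property, $\mathrm{LE}(X[0,\tau_{U_i}])$ and $\mathrm{LE}(X[0,\tau])$ agree until they first enter $B\subset F^{3\delta_2}$. By the first, both then remain in one ball of radius $\delta_1$. The two curves are thus within distance $C\delta_1$.

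By Lemma 5.3, the laws $\mathfrak m_{U_i,x}$ form a Cauchy sequence in the Prokhorov metric, and the LERW converges to their limit. ∎

### 5.3 Proof of Proposition 5.1

Suppose first that $D$ is bounded. We use Wilson's algorithm and induction on $j$, showing that the first $j$ paths converge and satisfy the conclusion of Proposition 4.1.

Assume this for $j-1$. Along a subsequence, we may suppose that these paths converge a.s. and that
$$F_m=(\mathbb G_m\setminus D)\cup\gamma^1_m\cup\dots\cup\gamma_m^{j-1}$$
is a.s. hittable. The limiting paths lie in the ranges of Brownian motions started at $x_1,\dots,x_{j-1}$, so they a.s. avoid $x_j$.

Conditionally on $F_m$, both Lemma 5.4 and Proposition 4.1 now apply to $\gamma^j_m$. The limiting conditional law depends only on the earlier limiting paths and on $x_j$. This completes the induction.

Now let $D=\mathbb R^3$. Choose radii $r_0<r_1<\dots<r_{2k}$ with all $x_j\in B(0,r_0/2)$, and write $B_i=B(0,r_i)$. Run Wilson's algorithm in $B_{2k}$ and in the whole space, using the same $k$ walks. Outside an event of probability $Ck\sum_ir_i/r_{i+1}$, no walk returns to $B_i$ after leaving $B_{i+1}$, for any $i$. Assume this holds.

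Suppose the two absorbing sets agree inside $B_i$ before step $j$, where $i=2(k-j+1)$. This is true for $j=1$. If the $j$-th walk is absorbed before leaving $B_i$, the two new paths coincide. Otherwise they agree until they first leave $B_{i-1}$, and afterwards both stay outside $B_{i-2}$. In either case, the new absorbing sets agree inside $B_{i-2}$.

The two tuples are therefore within spherical distance $C/r_0$. Letting $r_0$ and the ratios $r_{i+1}/r_i$ tend to infinity deduces the claim from the bounded case. ∎

## 6 Proofs of Theorems 1.1 and 1.3

### 6.1 Infinite volume

*Proof of Theorem 1.1.* By Theorem 1.2, $T$ has conditional law $\mathrm{USF}_{\mathbf a}$, where $\mathbf a$ has an ergodic law $\mathbb P$. Let $L=L(\mathbb P)$. By Proposition 3.3, $(\mathbf a,L)$ is a.s. a Brownian sequence. By Proposition 5.1, the conditional law of $\Gamma_m$ converges a.s. to a limit that depends only on $x_1,\dots,x_k$. Averaging over $\mathbf a$ gives the convergence under $P$.

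The same argument applies to $\mathbf a\equiv1$, which identifies the limit with that of the UST. For the UST, and whenever $\Phi$ and $P$ are symmetric, $L$ is scalar and can be absorbed into $m$. ∎

### 6.2 Bounded domains

*Proof of Theorem 1.3.* Uniqueness under (1.2) is Proposition 3.2. Let $P$ be the unique state, and let $\mathbb Q$ be the joint law of $(T,\sigma)$ under $P$ and (3.2). By Subsection 3.1, $\mathbb Q$ is ergodic. If $\Phi$ is symmetric, uniqueness makes $P$ symmetric. Let $\mathbb P$ and $L$ be as before.

Put $V_m=\{x\in\mathbb Z^3:m^{-1}Lx\in D\}$. Sample $T$ from $P^\Phi_{V_m}$. Sample marks by (3.2) at the sites appearing in (1.1), and put $\sigma_x=*$ elsewhere. As in (3.4), given the marks, $T$ is the wired tree with conductances $\mathbf a_\sigma$. Let $\mathbf a_m$ equal $\mathbf a_\sigma$ on $E(V_m)$, and equal an independent sample from $\mathbb P$ on the other edges.

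We claim that (3.5) holds in probability. Take a continuous $\varphi\ge0$ with compact support in $L^{-1}D$ and integral one. Consider the random measure
$$R_m=m^{-3}\sum_x\varphi(x/m)\,\delta_{(T,\sigma)^x},$$
where $(T,\sigma)^x$ is the configuration seen from $x$.

Every limit point of $E[R_m]$ is translation-invariant, has a Gibbs state as its first marginal, and has conditionally independent marks obeying (3.2). It therefore equals $\mathbb Q$. Consequently, every limit in law of $R_m$ is a random translation-invariant probability measure with mean $\mathbb Q$. An ergodic law is extreme among translation-invariant laws, so $R_m\to\mathbb Q$ in probability.

This gives (3.5) for $\varphi$ supported in $L^{-1}D$. For $\varphi$ supported outside its closure, (3.5) is the ergodic theorem. Since $\partial D$ has zero volume, the claim follows.

By separability, every sequence $m\to\infty$ has a subsequence along which $(\mathbf a_m)$ is a.s. $\mathbb P$-equidistributed. Propositions 3.3 and 5.1 give the convergence along that subsequence, always to the same limit. ∎

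*Proof of Corollary 1.4.* Theorem 1.3 gives $\gamma_m\to\mathcal K$ in law. By [HLS, Proposition 3.1], $\mathcal K$ a.s. does not touch a given ball without entering its interior. The hitting probabilities therefore converge to $P(\mathcal K\cap B(x,r)\ne\emptyset)$, whose asymptotics are given by [HLS, Theorem 1.4]. ∎

## 7 The planar case

Let $d=2$. By Theorem 1.2 and Proposition 3.3, it suffices to consider $\mathrm{USF}_{\mathbf a}$ for a fixed $\mathbf a\in\Omega$ whose walk on $L\mathbb Z^2$ converges to Brownian motion. We draw the lattice as $L\mathbb Z^2$, scaled so that edges have length at most one.

We use the theorem of [YY]: on an irreducible planar graph whose walk converges to Brownian motion, the LERW from the centre of a disc converges as a curve to the reversal of radial $\mathrm{SLE}_2$. What remains is to remove the boundary. Comparisons of this kind also appear in [BLR]; we give a direct proof.

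**Lemma 7.1.** *Let $r,M\geq C$, and let $V=B(0,Mr)\subset V'$ with $V'$ finite. The laws of the LERWs from $0$ in $V$ and in $V'$, stopped on leaving $B(0,r)$, are within total variation distance $C/\log M$.*

*Proof.* Let $\omega$ be a self-avoiding path from $0$, stopped on leaving $B(0,r)$. For $U\in\{V,V'\}$, the probability that the LERW in $U$ begins with $\omega$ is
$$
p(\omega)\,\exp\big(\nu\{\text{loops in }U\text{ meeting }\omega\}\big)\,\mathrm{Es}_U(\omega);\tag{7.1}
$$
see [LL, Chapter 9]. Here $p(\omega)$ is the product of the transition probabilities, and $\mathrm{Es}_U(\omega)$ is the probability that a walk from the tip leaves $U$ without returning to $\omega$.

We show that the ratio of (7.1) for $V'$ and for $V$ is independent of $\omega$ up to a factor $1+O(1/\log M)$. This suffices, since both are probability laws.

Let $A=B(0,r+1)$, and let $S_t$ be the outer vertex boundary of $B(0,t)$. Effective resistance bounds and Harnack's inequality show that, for $3r\le t\le t'$, a walk from $S_t$ reaches $S_{t'}$ before $A$ with probability comparable to $\log(t/r)/\log(t'/r)$. By planarity, a walk from $A$ hits $\omega$ before $S_{4r}$ with probability at least $c$. Combining the two facts,
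$$
\max_{y\in A}P_y\big(X\text{ reaches }S_{\sqrt M r}\text{ before hitting }\omega\big)\le C/\log M.\tag{7.2}
$$

*The loop factor.* Its ratio is the exponential of the mass of loops in $V'$ that meet $\omega$ and $V^c$. Replacing $\omega$ by $A$ changes this mass by $\nu_{V'\setminus\omega}(A\setminus\omega,V^c)$. This is at most $C/\log M$, by Lemma 2.2, (7.2) and Harnack's inequality on $S_{Mr}$.

*The escape factor.* Let $f_U(y)$ and $g_U(y)$ be the probabilities of leaving $U$ before hitting $\omega$ and $A$ respectively. Put $\mu_U(t)=\min_{S_t}g_U$. By the minimum principle, $g_U\geq\mu_U(t/2)$ outside $B(0,t/2)$. Harnack's inequality applied to $g_U-\mu_U(t/2)$ gives
$$\operatorname{osc}_{S_t}g_U\le C\big(\mu_U(t)-\mu_U(t/2)\big).$$
Sum this over dyadic $t\in[\sqrt Mr,Mr/4]$. The sum is at most $C\mu_U(Mr/4)\le C'\mu_U(\sqrt Mr)$. Hence there is one such $t$, independent of $\omega$, for which both $g_V$ and $g_{V'}$ are constant on $S_t$ up to a factor $1+O(1/\log M)$.

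By (7.2), on $S_t$ we have
$$0\le f_U-g_U\le\max_Af_U\le\frac{C}{\log M}\max_{S_t}f_U.$$
Thus $f_{V'}/f_V$ equals $\mu_{V'}(t)/\mu_V(t)$ on $S_t$, up to a factor $1+O(1/\log M)$. Both functions vanish on $\omega$ and are harmonic in $B(0,t)\setminus\omega$. By the maximum principle, the same comparison holds at the neighbours of the tip, and hence for $\mathrm{Es}_{V'}/\mathrm{Es}_V$. ∎

*Proof of Theorem 1.5.* In $\mathrm{USF}_{\mathbf a}$, the branch from $0$ begins with $\omega$ exactly when $\omega\subset T$ and removing its last edge leaves $0$ in a finite component. Whenever this occurs, it is witnessed by finitely many edges. By one-endedness, these events partition the probability space up to a null set. The law of the stopped branch is therefore the limit of the corresponding laws in $V'$ as $V'\uparrow\mathbb Z^2$.

By Lemma 7.1, the rescaled branch stopped at radius $\rho$ is within total variation distance $C/\log(R/\rho)$ of the stopped LERW in the disc of radius $R$. For each integer $R$, the LERW converges by [YY]. For all $\rho$ outside a countable set, stopping at radius $\rho$ is a.s. continuous for each of these limits.

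Letting $m\to\infty$ and then $R\to\infty$, we see that the stopped branch converges to a limit that does not depend on $\mathbf a$. Rescaling $m$ gives the statement for $\rho=1$. Taking $\mathbf a\equiv1$ identifies the limit with that of the UST. ∎
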